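\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm,enumerate,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\ff}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ed}{ergdim}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}

\begin{document}
\title{Ergodic dimension of special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $G$ is virtually the fundamental group of a compact special cube complex.
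We compute Gaboriau's ergodic dimension of $G$, apart from a low-dimensional ambiguity of Eilenberg--Ganea type.
It is the top degree in which an $L^2$-version of Alexander cohomology is nonzero for a subgroup of $G$ over some prime field.
The fields of positive characteristic cannot be omitted.
In particular, ergodic dimension can exceed rational cohomological dimension by an arbitrary amount, so it is not determined by the $L^2$-Betti numbers of subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group.
A \emph{random $G$-complex} consists of a measure preserving action of $G$ on a standard probability space $(\Omega,\mu)$ and a measurable equivariant family $\{\Sigma_x\}_{x\in\Omega}$ of simplicial complexes, with vertices in a fixed countable free $G$-set.
The \emph{ergodic dimension} $\ed(G)$ is the least dimension of an almost surely contractible random $G$-complex.
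This is a restatement of Gaboriau's definition \cite[D\'efinition 6.4]{g02}.
Ergodic dimension is an invariant of measure equivalence, hence of commensurability, and an infinite group has ergodic dimension $1$ exactly when it is treeable.

The problem of computing it goes back to \cite{g02}, and has been solved for few groups.
A nonzero $k^{th}$ $L^2$-Betti number of a subgroup gives $\ed(G)\ge k$.
Gaboriau and No\^us \cite{gn} refined this bound, and showed for instance that $F_2^d\times\zz$ has ergodic dimension $d+1$.
Upper bounds usually come from the geometric dimension of a measure equivalent group.
The main exception is a theorem of Conley, Gaboriau, Marks, and Tucker-Drob \cite{cgmt}: the fundamental group of a compact aspherical $n$-manifold, $n\ge2$, has ergodic dimension at most $n-1$.

We treat the virtually compact special groups of Haglund and Wise \cite{hw08}.
These include right-angled Artin groups (RAAGs), right-angled Coxeter groups, and, by Agol \cite{a13}, all cubulated hyperbolic groups.

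Let $H$ be a subgroup of a RAAG and let $\ff$ be a field.
The group algebra $\ff H$ has a canonical division ring of fractions $D_{\ff H}$, recalled in Section~\ref{s:series}.
For a homomorphism $\chi\colon H\to\zz$ with kernel $N$, let $D_{\ff,\chi}$ be the subring generated by $D_{\ff N}$ and $H$.
It equals $D_{\ff H}$ if $\chi=0$, and is otherwise a skew Laurent polynomial ring over $D_{\ff N}$.
Put
\[
e(G)=\max\{k \mid H^k(H;D_{\ff,\chi})\ne0 \text{ for some } H,\chi,\ff\},
\]
where $H$ runs over the type $F$ subgroups of $G$ that embed in a RAAG, and $\ff$ over the prime fields.

\begin{theorem}\label{t:main}
Let $G$ be a virtually compact special group. Then
\[
e(G)\le\ed(G)\le\max\{e(G),3\}.
\]
In particular, $\ed(G)=e(G)$ whenever $e(G)\ge3$.
\end{theorem}

By universal coefficients, $H^k(H;D_{\ff,\chi})$ is nonzero exactly when one of two things happens.
Either the $\ff$-$L^2$-Betti number
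\[
b_k^{(2)}(H;\ff)=\dim_{D_{\ff H}}H^k(H;D_{\ff H})
\]
is nonzero, or $H_{k-1}(H;D_{\ff,\chi})$ has torsion.
The latter module is an $L^2$-version of Cochran's higher-order Alexander modules \cite{c04}.
So for $d\ge3$ these are the only obstructions to $\ed(G)\le d$.

Avramidi, Okun, and Schreve \cite{aos21,aos24} showed that homology growth of special groups depends on the field.
Theorem~\ref{t:main} carries this over to ergodic dimension.

\begin{corollary}\label{c:gap}
For every $m\ge1$ there are compact special groups $\Gamma$ and $\Gamma'$ of rational cohomological dimension at most $2m$ with
\[
\ed(\Gamma)=\ed(\Gamma')=3m,\qquad \ed(\Gamma\times\Gamma')\le5m.
\]
\end{corollary}

\subsection*{The upper bound}
We construct a random retraction of the $d$-chains of the cube complex onto the $d$-boundaries.
Cutting along a sparse periodic set of hyperplanes leaves pieces of cohomological dimension at most $d$, and such a retraction exists on the pieces.
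This step uses the dimension drop argument of Fisher \cite{f24} and Fisher--Klinge \cite{fk24}, which grew out of work of Kielak \cite{k20}.

The main difficulty is to make these retractions converge as the cuts become sparser.
The absence of Alexander torsion gives a Runge property: a cocycle on the pieces agrees with a global cocycle away from the cuts.
Runge's theorem plays a similar role in Weiss's construction of measurable entire functions \cite{w97}.
Our property holds at first only with coefficients in rings of $p$-adic series, and Section~\ref{s:integral} gives a local-to-global principle that brings it back to $\zz$.

\subsection*{The lower bound}
A contractible random complex gives approximate primitives for Alexander cocycles, and we show that the error has rank less than one.
The rank function comes from two lemmas in a recent preprint of Chen \cite{c26}, which are stated in Section~\ref{s:lower}.
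The upper bound is independent of them.

\subsection*{Low dimensions}
If $e(G)$ is $1$ or $2$, the theorem does not give the exact value of $\ed(G)$.
The restriction $d\ge3$ enters only in the last step, where a splitting of chains is turned into a contractible complex.

\subsection*{Notation}
In Sections~\ref{s:cut} and~\ref{s:integral}, $G$ is the fundamental group of a compact cube complex with a local isometry to the Salvetti complex of a finitely generated RAAG $\cA$, and $X$ is its universal cover.
Thus $G\le\cA$, the vertices of $X$ are elements of $\cA$, and the edges are oriented and labelled by generators.
An object is \emph{periodic} if it is invariant under a finite index subgroup $G'\le G$.
The \emph{density} of a periodic set $E$ of cells is $|G'\backslash E|/[G:G']$.

\section{Series rings}\label{s:series}

Let $\phi(s)=1+x_s$ be the Magnus embedding of $\cA$ in the ring of integral power series in variables $x_s$, which commute when the corresponding generators do \cite{dk92}.
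Let $K_j$ consist of the $g$ for which $\phi(g)-1$ has no terms of degree less than $j$.
Then $K_1=\cA$ and $\bigcap K_j=1$.
The group $K_j/K_{j+1}$ is central in $\cA/K_{j+1}$, and the degree $j$ part $\phi_j$ of $\phi$ embeds it in a free abelian group.
Ordering each $K_j/K_{j+1}$ gives compatible bi-invariant orders on $\cA$ and on all $\cA/K_j$.

Let $H\le\cA$ and let $\Lambda$ be a commutative ring.
Denote by $\cS_j(H;\Lambda)$ the set of series $\sum_{h\in H}\lambda_hh$ whose support is well-ordered and meets every coset of $K_j$ in a finite set.
This is the Malcev--Neumann ring of $H/(H\cap K_j)$ with coefficients in $\Lambda[H\cap K_j]$.
These rings increase with $j$, and we put
\[
\cS(H;\Lambda)=\bigcup_j\cS_j(H;\Lambda),\qquad
\cO_p(H)=\varprojlim_k\cS(H;\zz/p^k).
\]
The next lemma is in the spirit of Eizenbud and Lichtman \cite{el87}.

\begin{lemma}\label{l:unit}
An element of $\cS(H;\Lambda)$ whose leading coefficient is a unit is invertible.
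\end{lemma}
\begin{proof}
We may assume that it is $1-z$, where $z\in\cS_j$ has positive support.
The support meets $K_j$ in a finite set, so it misses $K_l$ for some $l\ge j$.
Its image in $\cA/K_l$ is then positive and well-ordered, so $\sum z^n$ converges in $\cS_l$ by Neumann's lemma.
\end{proof}

Hence $\cS(H;\ff)$ is a division ring for every field $\ff$, and $D_{\ff H}$ is defined as the division subring generated by $\ff H$.
The lemma also shows that $D_{\qq H}\subset\bigcup_m\cS(H;\zz[1/m])$.
Series supported on distinct cosets of a subgroup are independent, so $D_{\ff H}$ is Hughes-free.
By Hughes's theorem \cite{h70}, the group algebra of a locally indicable group has at most one Hughes-free division ring of fractions.
So $D_{\ff H}$ is independent of the choices.

The ring $\cO_p(H)$ is $p$-torsion-free and $p$-adically complete, and its quotient by $p^k$ is $\cS(H;\zz/p^k)$.
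So each nonzero element is a power of $p$ times a unit, and $\cO_p(H)$ is a noncommutative discrete valuation ring.
The same observation on supports shows that the division subring of $\cO_p(H)[1/p]$ generated by $\qq H$ is Hughes-free.
Thus $D_{\qq H}$ also embeds in $\cO_p(H)[1/p]$.

For $\chi\colon H\to\zz$ with kernel $N$, let $\cO_{p,\chi}=\bigoplus_{t\in N\backslash H}\cO_p(N)t$, a subring of $\cO_p(H)$.
A \emph{contraction above $d$} of a cochain complex is a linear map $h$ of degree $-1$ with $\delta h+h\delta=1$ in degrees greater than $d$.
A finite complex of free modules has one exactly when its cohomology vanishes in those degrees.

\begin{lemma}\label{l:contraction}
Let $C^*$ be the cochain complex over $\zz H$ of a finite $K(H,1)$.
Suppose $H^k(H;D_{\ff,\chi})=0$ for all $k>d$ and all prime fields $\ff$.
Then there is $r_0$ so that, for every prime $p$, the complex $C^*\otimes\cO_{p,\chi}$ has a contraction above $d$ whose matrix entries are supported on $\{|\chi|\le r_0\}$.
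\end{lemma}
\begin{proof}
A contraction over $D_{\qq,\chi}$ has coefficients in some $\zz[1/m]$, and gives the required contraction for all $p\nmid m$ with a common $r_0$.
For the remaining primes it is enough to find any contraction.
Suppose that the top nonzero cohomology module $M$ of $C^*\otimes\cO_{p,\chi}$ has degree greater than $d$.
The complex splits above that degree, so $M$ is finitely generated and commutes with change of rings.
Now $\cO_{p,\chi}[1/p]$ contains $D_{\qq,\chi}$, and $\cO_{p,\chi}/p$ contains $D_{\ff_p,\chi}$.
Hence $M$ is killed by a power of $p$ and $M=pM$, a contradiction.
\end{proof}

\section{Cutting along hyperplanes}\label{s:cut}

In this section and the next, $d$ is a fixed integer with $d\ge e(G)$.

\subsection{Periodic matrices}
We use matrices whose rows and columns are indexed by periodic sets of cells of $X$, or by finite disjoint unions of such sets.
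If such a matrix $Y$ is $G'$-invariant, orbit representatives $\sigma_i,\tau_j$ identify it with the finite matrix whose entries are $\sum_{g\in G'}Y(\sigma_i,g\tau_j)g$.
We call $Y$ \emph{local}, an \emph{$\cS(\Lambda)$-matrix}, or an \emph{$\cO_p$-matrix} if these entries lie in $\Lambda G'$, $\cS(G';\Lambda)$, or $\cO_p(G')$, respectively.
These properties do not depend on the representatives, persist when $G'$ is made smaller, and are preserved by products.
Local matrices are integral unless we specify otherwise.

For example, the coboundary $\delta$ is local.
A matrix $c$ with rows indexed by the $d$-cells of a periodic subcomplex $P$ is a \emph{cocycle on $P$} if $\delta c$ vanishes in the rows belonging to $P$.
We extend matrices by zero when convenient.

\subsection{Patterns}
Let $\cW$ be a periodic set of hyperplanes with the same label, so that no two of them cross.
A \emph{height function} for $\cW$ is a map $\chi\colon X^{(0)}\to\zz$ that increases by $1$ along the edges dual to $\cW$ and is constant along the other edges.
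It is unique up to a constant.
If $G'$ preserves $\cW$, then $\chi(gx)=\chi(g)+\chi(x)$ for a homomorphism $\chi\colon G'\to\zz$.

Let $X(\chi,r,\ell)$ be the full subcomplex on the vertices whose height is at distance more than $r$ from $\ell\zz$.
It is periodic.
The height is constant along each side of a hyperplane in $\cW$, so the components of $X(\chi,r,\ell)$ are intersections of halfspaces.
By averaging, we can add a constant to $\chi$ so that the cells outside $X(\chi,r,\ell)$ have density $O((r+1)/\ell)$.

A \emph{pattern} is a finite intersection of such subcomplexes, and $X$ itself counts as a pattern.
The components of a pattern are convex.
If $G'$ preserves the pattern, the stabilizer in $G'$ of a component acts on it freely and cocompactly, so it has type $F$.
We call these groups the \emph{stabilizers} of the pattern.
A pattern has \emph{level $j$} if the vertex set of each component has finite image in $\cA/K_j$.
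As $\cA/K_j$ is torsion-free, this means that the stabilizers lie in $K_j$.

\begin{lemma}\label{l:level}
If $P$ has level $j$, there are height functions $\chi_1,\dots,\chi_n$ so that $P\cap\bigcap_iX(\chi_i+a_i,0,\ell_i)$ has level $j+1$ for all $a_i\in\zz$ and $\ell_i\ge1$.
\end{lemma}
\begin{proof}
We work in the power series ring modulo terms of degree greater than $j$.
Let $\mathcal E$ be the derivation that multiplies a monomial by its degree, and put $c(g)=(\mathcal E\phi(g))\phi(g)^{-1}$.
Then $c(gh)=c(g)+\phi(g)c(h)\phi(g)^{-1}$.
So along the edge from $g$ to $gs$, the function $c$ increases by
\[
v=\phi(g)\,x_s(1+x_s)^{-1}\phi(g)^{-1}.
\]
This depends only on the hyperplane $W$ dual to the edge, and $v(gW)=\phi(g)v(W)\phi(g)^{-1}$.
For $g\in K_j$ we have $c(gx)-c(x)=j\phi_j(g)$.

The displayed expression depends only on $s$ and $gK_j$, so $v$ takes finitely many values on each component of $P$.
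There are finitely many orbits of components.
Hence there is an integer $b\ge2$ so that distinct values on any one component remain distinct modulo $b$.
The hyperplanes with a given value of $v$ modulo $b$ form a periodic set, and they have the same label because the linear term of $v$ is $x_s$.
Let $\chi_1,\dots,\chi_n$ be height functions for these sets.

On a component of $P$, the function $c$ is an affine function of $\chi_1,\dots,\chi_n$.
On a component of the new pattern all the $\chi_i$ are bounded, so $c$ is bounded.
If $g\in K_j$ stabilizes that component, then $c(g^kx)-c(x)=kj\phi_j(g)$ is bounded in $k$.
Therefore $g\in K_{j+1}$.
\end{proof}

\subsection{The Runge property}
A pattern $P$ is \emph{$\eps$-tame} if it has a periodic subcomplex $Q$, called a \emph{core}, so that
\begin{enumerate}[\upshape(i)]
\item the cells of $X$ outside $Q$ have density less than $\eps$;
\item for every prime $p$, every $\cO_p$-matrix that is a $d$-cocycle on $P$ agrees on $Q$ with an $\cO_p$-matrix that is a cocycle on $X$.
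\end{enumerate}
Note that $X$ is $\eps$-tame for every $\eps>0$.
The next lemma is the only place where the upper bound uses nonzero $\chi$ in the definition of $e(G)$.

\begin{lemma}\label{l:runge}
Let $P$ be $\eps$-tame, let $\chi$ be a height function, and let $r\ge0$.
For all large $\ell$ there is $a$ so that $P\cap X(\chi+a,r,\ell)$ is $\eps$-tame.
\end{lemma}
\begin{proof}
Choose $G'$ preserving $P$ and the hyperplanes that define $\chi$.
Apply Lemma~\ref{l:contraction} to one component of $P$ in each $G'$-orbit.
For every $p$ this gives $\cO_p$-matrices $h$ that form a contraction above $d$ on $P$.
Moreover, $h(\sigma,\tau)=0$ unless the heights of all vertices of $\sigma$ and $\tau$ differ by at most a constant $r_1$, which is independent of $p$, $a$, and $\ell$.

Let $c$ be a cocycle on $P\cap X(\chi+a,r,\ell)$, extended by zero to $P$.
Computing on $P$, we have $\delta(c-h\delta c)=0$.
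The nonzero rows of $\delta c$ belong to cubes with a vertex outside $X(\chi+a,r,\ell)$.
So $c-h\delta c$ agrees with $c$ on $P\cap X(\chi+a,r+r_1,\ell)$.
It also agrees with a cocycle on $X$ on a core $Q$ of $P$.
Hence $Q\cap X(\chi+a,r+r_1,\ell)$ satisfies (ii), and it satisfies (i) for large $\ell$ and suitable $a$.
\end{proof}

A \emph{tame list} is a finite list of patterns $P_i$ and numbers $\eps_i$ with $P_i$ being $\eps_i$-tame.
A pattern $P$ is \emph{compatible} with the list if each $P_i\cap P$ is again $\eps_i$-tame.
By adding $(X,\eta)$ to the list, we can require that the cells outside $P$ have density less than $\eta$.
When we choose several patterns in turn, we replace each $P_i$ by $P_i\cap P$ after every choice.
Their intersection is then compatible with the original list.

\begin{lemma}\label{l:cut}
Given a tame list and integers $j$ and $\rho$, there are patterns $P\subset P^+$ so that $P$ is compatible with the list, $P^+$ has level $j$, and $P^+$ contains every vertex within edge distance $\rho$ of $P$.
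\end{lemma}
\begin{proof}
The pattern $X$ has level $1$.
Apply Lemma~\ref{l:level} repeatedly to obtain $P^+=\bigcap_iX(\chi_i+a_i,0,\ell_i)$, and put $P=\bigcap_iX(\chi_i+a_i,\rho,\ell_i)$.
The pairs $(a_i,\ell_i)$ are chosen one at a time by Lemma~\ref{l:runge}.
The same averaging as before provides a constant $a_i$ that works for the whole list.
\end{proof}

\begin{lemma}\label{l:truncate}
Suppose $A=BY$, where $A$ and $B$ are local matrices over $\Lambda$ and $Y$ is an $\cS(\Lambda)$-matrix.
Given a tame list and $\rho$, there are a compatible pattern $P$ and a local matrix $Y'$ over $\Lambda$, obtained by replacing some entries of $Y$ by zero, so that $A=BY'$ in all rows within distance $\rho$ of $P$.
\end{lemma}
\begin{proof}
Suppose the entries of $Y$ lie in $\cS_j$.
Take $P\subset P^+$ from Lemma~\ref{l:cut}, with a radius $\rho'$.
Keep the entry $Y(\sigma,\tau)$ only when $\sigma$ and $\tau$ lie in the same component of $P^+$.
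The resulting matrix $Y'$ is periodic.
Its rows are finitely supported since $P^+$ has level $j$, so it is local.

Take $\rho'$ large in terms of $A$, $B$, and $\rho$.
Then for any row within distance $\rho$ of $P$, the cells occurring in that row of $A$ or $B$ lie in one component $C$ of $P^+$.
That row of $BY'$ is the restriction to $C$ of the corresponding row of $BY=A$, which is already supported in $C$.
\end{proof}

\subsection{Dimension drop}

\begin{proposition}\label{p:drop}
Every tame list has a compatible pattern whose stabilizers have cohomological dimension at most $d$.
\end{proposition}
\begin{proof}
We first recall the argument of \cite{f24,fk24}.
Let $H\le G$ have type $F$ and $\cd H\le k$, where $k>d$, and let $\ff$ be a prime field.
Take a resolution $0\to M_k\xrightarrow{\partial}M_{k-1}\to\cdots$ of $\ff$ by finitely generated projective $\ff H$-modules.
Since $H^k(H;D_{\ff H})=0$, the map $\partial$ becomes split injective over $D_{\ff H}$, and hence over some $\cS_j=\cS_j(H;\ff)$.
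Put $K=H\cap K_j$, and let $V$ be a right $\ff K$-module.
The map $V\otimes_{\ff K}\ff H\to V\otimes_{\ff K}\cS_j$ is injective, because restricting a series to a coset of $K$ is $\ff K$-linear.
It follows that $V\otimes_{\ff K}\partial$ is injective, that is, $H_k(K;V)=0$.
So $K$ has homological dimension less than $k$ over $\ff$, and its type $F$ subgroups have $\cd_\ff<k$.

Now suppose that a compatible pattern has stabilizers of dimension at most $k>d$.
We may start with $X$.
By the first paragraph and Lemma~\ref{l:cut}, there is a smaller compatible pattern whose stabilizers $H'$ have $\cd_\qq H'<k$.
The modules $H^k(H';\zz H')$ are finitely generated, and there are finitely many up to conjugation, so some integer $m>0$ kills them all.
Thus $\cd_{\zz[1/m]}H'<k$.

Repeat this for the fields $\ff_p$ with $p\mid m$.
For a stabilizer $H''$ of the resulting pattern, the finitely generated module $M=H^k(H'';\zz H'')$ satisfies $M[1/m]=0$, and $M=pM$ for all $p\mid m$.
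Hence $M=0$ and $\cd H''<k$.
We conclude by descending induction on $k$.
\end{proof}

\section{Integral solutions}\label{s:integral}

Lemma~\ref{l:truncate} does not apply to $\cO_p$-matrices.
The following substitute allows a small set of the equations to be altered.

\begin{proposition}\label{p:integral}
Let $A$ and $B$ be local matrices, and suppose that for every prime $p$ there is an $\cO_p$-matrix $Y_p$ with $A=BY_p$.
Given a tame list and $\eps>0$, there are a compatible pattern $P$ and local matrices $S$ and $Y$ so that the nonzero rows of $S$ have density less than $\eps$, and
\[
A(1-S)=BY
\]
in the rows belonging to $P$.
\end{proposition}
\begin{proof}
View $A$, $B$, and $Y_2$ as finite matrices for a suitable $G'$.
The columns of $A$ lie in the span of those of $B$ over the division ring $\cO_2(G')[1/2]$, hence also over its division subring $D_{\qq G'}$.
Let $B_0$ be a maximal independent set of columns of $B$.
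Then $(A\mid B)=B_0Z$, where $Z$ is an $\cS(\zz[1/m_0])$-matrix for some $m_0\ge2$.

Put $\eta=\eps/m_0$.
Apply Lemma~\ref{l:truncate} to $Z$ and clear denominators.
This gives a power $m$ of $m_0$, a local matrix $U=(U_1\mid U_2)$, and a compatible pattern $P_1$ with complement of density less than $\eta$, so that
\begin{equation}\label{e:U}
mA=B_0U_1,\qquad mB=B_0U_2\qquad\text{in the rows belonging to }P_1.
\end{equation}

Fix $p\mid m_0$ and put $W=U_1-U_2Y_p$.
Choose a finite index subgroup $G''\le G'$ that preserves all the data.
By \eqref{e:U}, the finite matrix $B_0W$ over $\cO_p(G'')$ has fewer than $\eta[G:G'']$ nonzero rows.
The matrix $B_0$ has a left inverse over $\cO_p(G')[1/p]$, and therefore over $\cO_p(G'')[1/p]$.
So $W$ has rank less than $\eta[G:G'']$.

The columns of $W$ span a free module over the valuation ring $\cO_p(G'')$, and by Nakayama's lemma some of them form a basis.
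Hence $W=WS_p$ for an $\cO_p$-matrix $S_p$ whose nonzero rows have density less than $\eta$.
Equivalently,
\[
U_1=U_1S_p+U_2Y_p(1-S_p).
\]
Reduce this modulo the power of $p$ dividing $m$, and use the Chinese remainder theorem.
We get $\cS(\zz/m)$-matrices $\bar S$ and $\bar Y$ with $U_1=U_1\bar S+U_2\bar Y$, where the nonzero rows of $\bar S$ have density less than $\eps$.

Apply Lemma~\ref{l:truncate} to this equation, and lift the result to local integral matrices $S$ and $Y'$ with the same supports.
There are then a compatible pattern $P\subset P_1$ and a local matrix $M$ with
\[
U_1(1-S)-U_2Y'=mM
\]
in all rows within a prescribed distance of $P$.
Take this distance large in terms of $B_0$ and multiply by $B_0$.
By \eqref{e:U}, we have $mA(1-S)-mBY'=mB_0M$ in the rows belonging to $P$.
As $B_0$ consists of columns of $B$, we can take $Y=Y'+M$.
\end{proof}

\section{Examples}\label{s:examples}

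The first example shows why nonzero characters appear in $e(G)$, and the second why finite fields do.

\begin{example}
Let $G=F_2^d\times\zz$ and let $\chi$ be the projection to $\zz$, with kernel $N=F_2^d$.
Then $H^{d+1}(G;D_{\qq,\chi})\cong H^d(N;D_{\qq N})\ne0$.
So $e(G)=d+1$, in agreement with \cite{gn}, although all $L^2$-Betti numbers of $G$ vanish.
\end{example}

\begin{example}
Let $L$ be a finite flag complex, and let $G_L$ be the graph product over $L$ of cyclic groups of order $q$.
Let $\Gamma_L$ be the kernel of the map to the direct product of the vertex groups, and let $n$ be its index.
Then $\Gamma_L$ is the fundamental group of the polyhedral product over $L$ of copies of a star with $q$ edges, relative to its leaves.
This complex is special: it has a local isometry to the Salvetti complex of the RAAG with generators $(v,i)$, where $v\in L^{(0)}$ and $1\le i\le q$, in which $(v,i)$ and $(w,j)$ commute when $v$ and $w$ are adjacent.

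The group $G_L$ acts properly on its Davis complex $Z$, which is contractible.
The action has a strict fundamental domain $K$, the cone on the barycentric subdivision $\partial K$ of $L$.
The singular set $Y_L=G_L\cdot\partial K$ satisfies
\begin{equation}\label{e:strict}
C_*(Z,Y_L)=\zz G_L\otimes C_*(K,\partial K).
\end{equation}
We use this splitting as in Okun--Schreve \cite[Theorem 5.1]{os24} and in \cite{aos24}.
If $\partial K$ has $c$ simplices, then $\Gamma_L\backslash Y_L$ has at most $nc/q$ cells.
The exact sequence of the pair gives
\begin{equation}\label{e:betti}
\bigl|b_k^{(2)}(\Gamma_L;\ff)-n\dim\tilde H_{k-1}(L;\ff)\bigr|\le nc/q.
\end{equation}

Let $L_p$ be a flag triangulation of $S^1\cup_pD^2$, as in the examples of Bestvina and Mess \cite{bm91}.
Let $L$ be the join of $m$ copies of $L_p$, take $q>c$, and write $\Gamma_{p,m}=\Gamma_L$.
Then $\dim Z=3m$, and \eqref{e:betti} gives $b_{3m}^{(2)}(\Gamma_{p,m};\ff_p)>0$.
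So $e(\Gamma_{p,m})=3m$.

If $\ff$ has characteristic other than $p$, then $Y_{L_p}$ is $\ff$-acyclic by \eqref{e:strict}.
The group $\Gamma_{p,m}$ acts freely on the product of $m$ copies of this $2$-complex, so $\cd_\ff\Gamma_{p,m}\le2m$.
It follows that $\Gamma_{2,m}\times\Gamma_{3,m}$ has cohomological dimension at most $5m$ over every field, and $e(\Gamma_{2,m}\times\Gamma_{3,m})\le5m$.
Thus Corollary~\ref{c:gap} follows from Theorem~\ref{t:main}.
\end{example}

\section{Ergodic dimension}

\subsection{The lower bound}\label{s:lower}
Let $H$ be an infinite finitely generated subgroup of a RAAG, and let $\ff$ be a prime field.
Suppose $H$ acts on $(\Omega,\mu)$ preserving the measure, with the profinite completion $\widehat H$ as a factor.
Write $\ff(\Omega)$ for the ring of measurable $\ff$-valued functions.
We use two results of Chen.
\begin{enumerate}[\upshape(i)]
\item \cite[Lemma 4.1]{c26} The crossed product $\ff(\Omega)\rtimes H$ has a unital homomorphism to a von Neumann regular ring $R$ with a Sylvester matrix rank function $\rk$, so that $\rk(1_E)=\mu(E)$ for every measurable $E$.
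\item \cite[Lemma 3.3]{c26} Because $\Omega$ has every finite transitive $H$-set as a factor, any such rank function agrees on matrices over $\ff H$ with the rank over $D_{\ff H}$.
\end{enumerate}

Divide $R$ by the ideal of elements of rank zero.
Square matrices of full rank are then invertible, so the universal localization of $\ff H$ at the matrices invertible over $D_{\ff H}$ maps to $R$.
This localization is a local ring with residue ring $D_{\ff H}$ \cite[Chapter 7]{c06}, and by Cramer's rule and (ii) its maximal ideal has rank zero.
So $\ff H\to R$ extends to $D_{\ff H}$, and $\rk$ restricts to the usual integer-valued rank there.

\begin{theorem}\label{t:lower}
Let $H$ be a type $F$ subgroup of a RAAG, and let $\chi\colon H\to\zz$ be a homomorphism.
Then $H^k(H;D_{\ff,\chi})=0$ for every $k>\ed(H)$ and every prime field $\ff$.
\end{theorem}
\begin{proof}
We may assume $H\ne1$.
Let $\{\Sigma_x\}$ be a contractible random $H$-complex of dimension less than $k$.
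Replace $\Omega$ by $\Omega\times\widehat H$ and take $R$ as above.

Let $E$ be the universal cover of a finite $K(H,1)$.
There are measurable equivariant families of chain maps $C_*(E)\to C_*(\Sigma_x)\to C_*(E)$, and of homotopies $h_x$ from their composite to the identity.
They are constructed by the usual induction on degree: on each orbit representative, choose the first admissible finite chain in a fixed enumeration.
Since $C_k(\Sigma_x)=0$, every $k$-cell $\tau$ satisfies
\begin{equation}\label{e:homotopy}
\tau=h_x\partial\tau+\partial h_x\tau.
\end{equation}

Give the cells of $E$ integer heights so that $g\in H$ raises heights by $\chi(g)$.
Let $a$ bound the difference between the heights of a cell and of any cell in its boundary.
Put $N=\ker\chi$.
Cochains with coefficients in $D_{\ff,\chi}$ are the same as $N$-equivariant $D_{\ff N}$-valued cochains on $E$ that vanish outside a bounded range of heights.
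Let $u$ be such a $k$-cocycle, supported in heights $[-r,r]$.

Fix $n>r+2a$.
For a $(k-1)$-cell $\sigma$ and a $k$-chain $c$, let $\Omega(\sigma,c)=\{x\mid h_x\sigma=c\}$.
For each $\sigma$ of height in $[-n,n]$, choose a finite set $\mathcal C_\sigma$ of $k$-chains, $N$-equivariantly, and put
\[
v(\sigma)=\sum_{c\in\mathcal C_\sigma}1_{\Omega(\sigma,c)}\,u(c)\in R.
\]
Put $v(\sigma)=0$ at the other heights.
Then $v$ is $N$-equivariant.
We estimate the rank of $(u-\delta v)(\tau)$, which vanishes unless $\tau$ has height in $[-n-a,n+a]$.

Suppose first that the height of $\tau$ is within $a$ of $\pm n$.
The number of $N$-orbits of such cells is bounded independently of $n$, and $u(\tau)=0$.
For a face $\sigma$ of $\tau$, the rank of $v(\sigma)$ is at most the probability that $h_x\sigma$ involves a cell of height in $[-r,r]$.
The chains $h_x\sigma$ are finite and $H$-equivariant, so this probability tends to zero as $n\to\infty$, uniformly in $\sigma$.
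Fix $n$ so that these orbits contribute total rank less than $1/2$, whatever the sets $\mathcal C_\sigma$ are.

Suppose next that $\tau$ has height in $[-n+a,n-a]$.
Let $\Omega_\tau$ be the event that $h_x\sigma\in\mathcal C_\sigma$ for all faces $\sigma$ of $\tau$.
By \eqref{e:homotopy} we have $u(h_x\partial\tau)=u(\tau)$, and so $1_{\Omega_\tau}(u-\delta v)(\tau)=0$.
There are finitely many $N$-orbits of such cells.
If the sets $\mathcal C_\sigma$ are large enough, these orbits also contribute total rank less than $1/2$.

Now regard $\delta$ as a finite matrix over $\ff N$, defined on the cochains supported in heights $[-n,n]$, and regard $u$ as a column.
Then
\[
\rk(\delta\mid u)=\rk(\delta\mid u-\delta v)<\rk(\delta)+1.
\]
Both $\rk(\delta\mid u)$ and $\rk(\delta)$ are ranks over the division ring $D_{\ff N}$.
So they are equal, and $u$ is a coboundary.
\end{proof}

\subsection{The upper bound}
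We return to the setting of Sections~\ref{s:cut} and~\ref{s:integral}.
Write $C_d=C_d(X;\zz)$, and let $B_d\subset C_d$ be the boundaries.

\begin{theorem}\label{t:retraction}
If $d\ge e(G)$, there is a measurable equivariant family of retractions $\theta_x\colon C_d\to B_d$, defined for almost every $x\in\widehat G$.
\end{theorem}
\begin{proof}
A row of a local matrix whose columns are indexed by $d$-cells can be read as a $d$-chain.
We construct $2^{-j}$-tame patterns $P_j$ and local matrices $\theta_j$ on the $d$-cells of $X$ so that
\begin{enumerate}[\upshape(a)]
\item every row of $\theta_j$ is a boundary;
\item $\delta\theta_j=\delta$ in the rows belonging to $P_j$;
\item the rows in which $\theta_{j+1}\ne\theta_j$ have density less than $2^{1-j}$.
\end{enumerate}

If the stabilizers of a pattern have cohomological dimension at most $d$, then the pattern has a local contraction $h$ above $d$.
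The matrix $h\delta$ satisfies (a) and (b) for that pattern.
The matrix $\pi=1-h\delta$ is a cocycle on the pattern, and $\pi c=c$ for every cocycle $c$ on it.
In particular, Proposition~\ref{p:drop} provides $P_1$ and $\theta_1$.

Suppose that $P_j$ and $\theta_j$ are given.
By Proposition~\ref{p:drop}, there is a $2^{-j-1}$-tame pattern $P'$ with stabilizers of dimension at most $d$ so that $P_j\cap P'$ is $2^{-j}$-tame.
Let $\theta'$ satisfy (a) and (b) for $P'$.
Then $c=\theta_j-\theta'$ restricts to a cocycle on $P_j\cap P'$.
The stabilizers of $P_j\cap P'$ also have dimension at most $d$.
Let $\pi$ be the matrix above for this pattern, and let $Q$ be a core for it.

For every $p$, tameness gives an $\cO_p$-matrix $Y_p$, vanishing in the rows of $Q$, so that $\pi-Y_p$ is a cocycle on $X$.
Thus Proposition~\ref{p:integral} applies, with $A=\delta\pi$ and with $B$ consisting of the columns of $\delta$ indexed by the $d$-cells outside $Q$.
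We obtain a $2^{-j-1}$-tame pattern $P_{j+1}\subset P'$ and local matrices $S$ and $Y$, with $Y$ vanishing in the rows of $Q$, so that
\[
T=\pi(1-S)-Y
\]
is a cocycle on $P_{j+1}$.
Since $\pi$ is local and was fixed first, we can arrange that the nonzero rows of $\pi S$ have density less than $2^{-j}$.

Put $\theta_{j+1}=\theta'+Tc$.
It satisfies (a) because the rows of $c$ are boundaries, and (b) because $T$ is a cocycle on $P_{j+1}$.
In a row of $Q$ where $\pi S$ vanishes, it equals $\theta'+\pi c=\theta_j$.
This proves (c).

The translate $x\theta_j$ of a periodic matrix by $x\in\widehat G$ is well defined, and so is the translate of a periodic set of cells.
If such a set has density $\eta$, a given cell lies in its translate by a Haar random $x$ with probability at most $\eta$.
By the Borel--Cantelli lemma, for almost every $x$, each row of $x\theta_j$ is eventually constant and each cell eventually lies in $xP_j$.
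Let $\theta_x(\sigma)$ be the eventual value of the row indexed by $\sigma$.
Then $\theta_x$ maps $C_d$ to $B_d$ by (a), and fixes every $\partial\tau$ by (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
A random $G$-complex is also a random $H$-complex for each $H\le G$, so Theorem~\ref{t:lower} gives $e(G)\le\ed(G)$.

Let $d=\max\{e(G),3\}$.
Passing to a finite index subgroup preserves $\ed$ and does not increase $e$, so we may assume that $G$ is as in Theorem~\ref{t:retraction}.
We follow the argument of Eilenberg and Ganea.
For every $d$-cube $\sigma$ and every $n\ge1$, attach a $(d-1)$-sphere $\sigma^{(n)}$ to the $(d-1)$-skeleton of $X$ at the initial vertex of $\sigma$.
The resulting free $G$-complex $X'$ is $(d-2)$-connected, and we triangulate it equivariantly.
Since $d\ge3$,
\[
\pi_{d-1}(X')=H_{d-1}(X')=\partial C_d\oplus\bigoplus_{n\ge1}C_d^{(n)},
\]
where each $C_d^{(n)}$ is a copy of $C_d$.
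Define $f_x\colon\bigoplus_{n\ge0}C_d^{(n)}\to H_{d-1}(X')$ by
\[
f_x(c^{(0)})=\partial c+(\theta_xc)^{(1)},\qquad
f_x(c^{(n)})=(c-\theta_xc)^{(n)}+(\theta_xc)^{(n+1)}\quad(n\ge1).
\]
Write $C_d=\ker\theta_x\oplus B_d$.
The map $f_x$ takes the $0^{th}$ copy of $\ker\theta_x$ isomorphically to $\partial C_d$, fixes the other copies of $\ker\theta_x$, and shifts the copies of $B_d$ by one.
So it is an isomorphism.

For each $d$-cube $\sigma$ and each $n\ge0$, represent $f_x(\sigma^{(n)})$ by a simplicial map from a triangulated $(d-1)$-sphere, and attach its simplicial mapping cone to $X'$.
There are countably many such maps, so we can choose them measurably for orbit representatives $\sigma$ and extend equivariantly.
The resulting complexes $\Sigma_x$ are $d$-dimensional, simply connected, and acyclic.
Hence $\ed(G)\le d$.
\end{proof}

\end{document}
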